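\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\Q}{\mathcal Q}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lap}{\Delta_{g,\varphi}}
\newcommand{\one}{\mathbf 1}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
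\let\Im\relax\DeclareMathOperator{\Im}{Im}

\title{Unique continuation and control for Schr\"odinger and heat operators\\ with H\"older metrics in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in two space dimensions, unique continuation for Schr\"odinger operators holds across every non-characteristic hypersurface, and from every open set, as soon as the time independent metric is H\"older continuous with some exponent, however small. The lower order terms are bounded in space and Gevrey in time. For the same metrics we prove a spectral inequality, the null controllability of the heat equation from any open set in any time, and the logarithmic decay of damped waves. All these statements are false in dimension three. The proof combines $(i)$ a Carleman estimate for vector valued functions, whose weight depends on the function and is built from a Gaussian average over its real projections, and $(ii)$ a regularization in time which turns the evolution equation into an elliptic inequality with values in a Hilbert space.
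\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Background and results}

This article concerns the regularity in space that is needed for \emph{unique continuation} for the operators
\begin{equation}\label{e:P}
P=i\rho(x)\p_t+\sum_{j,k=1}^d\p_{x_j}A^{jk}(x)\p_{x_k}+\sum_{j=1}^d b^j(t,x)\p_{x_j}+q(t,x)
\end{equation}
on $I\times V$. Here $I$ is an open interval, $V\subset\R^d$ is open and connected, and the matrix $A$ is real, symmetric and positive definite. The choice $\rho=1$ gives Schr\"odinger operators and $\rho=i$ gives heat operators. The \emph{local} problem asks whether a solution of $Pu=0$ which vanishes on one side of a hypersurface $\{\Psi=0\}$ vanishes near it. The hypersurface is assumed non-characteristic, which means $\nabla_x\Psi\ne0$. The \emph{global} problem asks whether, for a nonempty open set $\omega\subset V$,
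\begin{equation}\label{e:global}
\big(Pu=0\text{ in }I\times V,\quad u=0\text{ in }I\times\omega\big)\ \Longrightarrow\ u=0\text{ in }I\times V.
\end{equation}
Property \eqref{e:global} is dual to approximate controllability, and its quantitative forms lead to null controllability and to stabilization.

For Schr\"odinger operators, both questions have a positive answer when the coefficients are analytic in time and regular enough in space, by the theorem of Tataru, Robbiano--Zuily and H\"ormander \cite{Tat95,RZ98,Hor97,Tat99}, which followed the work of Robbiano \cite{Rob91}. Filippas, Laurent and L\'eautaud \cite{FLL24} lowered the assumptions to a Lipschitz metric and lower order terms that are Gevrey~$2$ in time and bounded in space. Lipschitz regularity is also the standard assumption for the null controllability of the heat equation \cite{LR95,FI96,BM23}, with piecewise versions across regular interfaces \cite{DOP02,LRR11}. As pointed out in \cite{FLL24}, it is essentially necessary when $d\ge3$, because of the elliptic counterexamples of Pli\'s \cite{Pli63} and K.~Miller \cite{Mil74}. Filonov \cite{Fil01} even constructed a compactly supported eigenfunction of $\dv(A\nabla)$ with $A\in C^{0,\alpha}$ for all $\alpha<1$. For some relaxations of the Lipschitz condition in the elliptic case, see \cite{Jez25}. When $d=1$, on the other hand, the heat equation is null controllable with bounded measurable coefficients \cite{AE08}.

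The case $d=2$ lies in between; see the discussion of rough coefficients in \cite{Zua07}. A \emph{single real} elliptic equation in the plane has unique continuation with bounded measurable coefficients \cite{BN55,Ale12}, and there are strong quantitative results for real potentials \cite{KSW15,LMNN}. These rely on quasiconformal maps and nodal lines attached to one real function. An evolution equation is not of this kind. It leads to $\dv(A\nabla u)=zu$ with $z$ \emph{complex}, or to sums of eigenfunctions, that is, to real \emph{systems}. Moreover one needs estimates which grow more slowly than $e^{C|z|}$. Classical Carleman estimates apply to such systems, but they differentiate $A$. Isothermal coordinates remove the anisotropy and settle the case $\det A=1$ of the Laplace--Beltrami operator. In general they leave an operator $\dv(\gamma\nabla)$, where $\gamma=\sqrt{\det A}$ is no smoother than $A$.

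We show that in dimension two \emph{any H\"older exponent suffices}. To our knowledge, none of the results below was known for general H\"older coefficients. Throughout the article we fix
\[
0<\alpha\le\frac12,\qquad \beta:=\frac1{1+\alpha}\in\Big[\frac23,1\Big).
\]
Coefficients with a larger H\"older exponent are covered by taking $\alpha=1/2$.

\begin{definition}
Let $\mathcal B$ be a Banach space and $s\ge1$. The Gevrey class $\G^s(I;\mathcal B)$ consists of the $f\in C^\infty(I;\mathcal B)$ such that on each compact subinterval one has $\|f^{(n)}(t)\|_{\mathcal B}\le CR^nn!^s$ for some $C,R>0$ and all $n\in\N$.
\end{definition}

\begin{theorem}[Local unique continuation]\label{t:local}
Let $d=2$, $A\in C^{0,\alpha}_\loc(V)$, $\rho\in L^\infty(V;\C)$, and $b^j,q\in\G^s(I;L^\infty(V;\C))$ with $s<1+\alpha$. Let $\Psi\in C^1(I\times V;\R)$ satisfy $\Psi(t_0,x_0)=0$ and $\nabla_x\Psi(t_0,x_0)\neq0$. Then there is a neighborhood $W$ of $(t_0,x_0)$ such that, for all $u\in H^{-1}_\loc(I;H^1_\loc(V))$,
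\[
\big(Pu=0\text{ in }I\times V,\quad u=0\text{ in }\{\Psi>0\}\big)\ \Longrightarrow\ u=0\text{ in }W.
\]
\end{theorem}

For the global statements, $\M$ denotes a connected surface of class $C^{1,\alpha}$, with a Riemannian metric $g$ and a positive density $\varphi$, both locally of class $C^{0,\alpha}$. In local coordinates we set
\[
\Lap=\varphi^{-1}\dv(A\nabla),\qquad A=\varphi\,g^{-1}.
\]
This includes $\dv(A\nabla)$ on a planar domain, for any H\"older matrix $A$.

\begin{theorem}[Global unique continuation]\label{t:global}
Assume $\p\M=\emptyset$ and let $\omega\subset\M$ be open and nonempty. Let $\rho\in L^\infty_\loc(\M;\C)$, and let $q$ and the components of the vector field $b$ belong to $\G^s(I;L^\infty(K;\C))$ for all compact $K$, with $s<1+\alpha$. If $u\in H^{-1}_\loc(I;H^1_\loc(\M))$ satisfies
\[
i\rho\,\p_tu+\Lap u+b\cdot\nabla u+qu=0\ \text{ in }I\times\M,\qquad u=0\ \text{ in }I\times\omega,
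\]
then $u=0$ in $I\times\M$.
\end{theorem}

All our results come from the following elliptic estimate. In it, $\HH$ is a real separable Hilbert space, $\Lap$ acts componentwise, and $|\cdot|$ is the pointwise norm. Complex Hilbert spaces are regarded as real ones.

\begin{theorem}[Propagation of smallness for systems]\label{t:smallness}
Let $\omega\subset\M$ be open and nonempty. Consider $M\ge1$, $f\in L^2(\M)$ and $u\in H^1(\M;\HH)$ such that $\Lap u\in L^2(\M;\HH)$ and
\begin{equation}\label{e:ineq}
|\Lap u|\le M|u|+M^{1-\beta}|\nabla u|+f\quad\text{almost everywhere}.
\end{equation}
\begin{enumerate}
\item If $\p\M=\emptyset$ and $K\subset\M$ is compact, then
\begin{equation}\label{e:interp}
\|u\|_{H^1(K)}\le e^{CM^\beta}\big(\|u\|_{L^2(\omega)}+\|f\|_{L^2}\big)^{\vartheta}\big(\|u\|_{H^1(\M)}+\|f\|_{L^2}\big)^{1-\vartheta}.
\end{equation}
\item If $\M$ is compact and $u$ satisfies the Dirichlet or the Neumann condition on $\p\M$ (which may be empty), then
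\begin{equation}\label{e:compact}
\|u\|_{H^1(\M)}\le e^{CM^\beta}\big(\|u\|_{L^2(\omega)}+\|f\|_{L^2}\big).
\end{equation}
\end{enumerate}
The constants $C>0$ and $\vartheta\in(0,1)$ do not depend on $\HH$, $M$, $f$ or $u$.
\end{theorem}

The two important features are that the number of components is arbitrary, and that $\beta<1$.

\subsection{Application to controllability and stabilization}

In this subsection $\M$ is compact, with or without boundary, and $\omega\subset\M$ is open and nonempty. For instance, $\M$ may be the closure of a bounded planar domain of class $C^{1,\alpha}$. We fix a real measurable function $\rho$, bounded above and below by positive constants. We let $\mathsf L$ be the nonnegative self-adjoint realization of $-\rho^{-1}\Lap$ on $L^2(\M,\rho\varphi)$, with Dirichlet or Neumann conditions.

\subsubsection{Spectral inequality, null controllability of the heat equation}

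The next statement is a version of the Lebeau--Robbiano spectral inequality.

\begin{theorem}\label{t:spectral}
There is $C>0$ such that, for all $\Lambda\ge2$ and all $v$ in the range of $\one_{[0,\Lambda]}(\mathsf L)$,
\[
\|v\|_{L^2(\M)}\le e^{C\Lambda^\beta\log\Lambda}\|v\|_{L^2(\omega)}.
\]
\end{theorem}

\begin{corollary}\label{c:heat}
For every $a>1/\alpha$ there is $C>0$ with the following property. For all $T\in(0,1]$ and $v_0\in L^2(\M)$, there is $f$ with $\|f\|_{L^2((0,T)\times\omega)}\le e^{CT^{-a}}\|v_0\|_{L^2}$ such that the solution of
\[
\p_tv+\mathsf Lv=\one_\omega f,\qquad v(0)=v_0,
\]
satisfies $v(T)=0$.
\end{corollary}

\subsubsection{Schr\"odinger and damped wave equations}

\begin{corollary}\label{c:schr}
Let $T>0$ and $q\in L^\infty((0,T)\times\M)\cap\G^s((0,T);L^\infty(\M;\C))$ with $s<1+\alpha$. For all $v_0,v_1\in L^2(\M)$ and $\eps>0$, there is $f\in L^2((0,T)\times\omega)$ such that the solution of $i\p_tv-\mathsf Lv+qv=\one_\omega f$, $v(0)=v_0$, satisfies $\|v(T)-v_1\|_{L^2}\le\eps$.
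\end{corollary}

We also extend Lebeau's logarithmic decay \cite{Leb96} to H\"older metrics, with a smaller power of the logarithm.

\begin{corollary}\label{c:wave}
Assume that $\p\M\ne\emptyset$ and take Dirichlet conditions. Let $\mathsf d\in L^\infty(\M)$ be nonnegative, and bounded below by a positive constant on $\omega$. Then the solutions of $\p_t^2u+\mathsf Lu+\mathsf d\,\p_tu=0$ satisfy
\[
\|(u,\p_tu)(t)\|_{H^1_0\times L^2}\le\frac{C}{(\log(2+t))^{(1+\alpha)/2}}\,\|(u,\p_tu)(0)\|_{D(\mathsf L)\times H_0^1},\qquad t\ge0 .
\]
\end{corollary}

\subsection{Remarks}

\subsubsection{Remarks on the dimension and on the exponents}
Filonov's eigenfunction shows that all the statements above fail in dimension $d\ge3$. For $\alpha=1/2$, Theorem~\ref{t:smallness} has the exponent $2/3$, which is already the optimal one for the flat Laplacian by Meshkov's example \cite{Mes92}. We do not know whether $\beta$ is optimal for $\alpha<1/2$, and we make no claim that the Gevrey index $1+\alpha$ is. For Lipschitz metrics and $\rho=1$, the theorem of \cite{FLL24} allows the larger index $2$.

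\subsubsection{Remarks on the coefficients}
Since $\beta\to1$ as $\alpha\to0$, our method does not reach bounded measurable matrices $A$, and we leave this case open. No regularity or sign is required of $\rho$ in Theorems~\ref{t:local} and~\ref{t:global}. It is essential for our proof that $A$ be real, independent of time, and the same for all components of $u$.

\subsection{Idea of the proof, structure of the paper}

The Carleman estimate for the Laplacian gains a factor $\tau^{3/2}$, where $\tau$ is the large parameter. Smoothing a H\"older coefficient at scale $1/\tau$ produces an error of size $\tau^{2-\alpha}$. A perturbation argument thus has no chance when $\alpha<1/2$, and the error has to be removed by other means.

In suitable coordinates, the gradient of $u$ is encoded in a complex vector valued function $F$ with
\begin{equation}\label{e:idea}
|\db F|\lesssim\tau^{-\alpha}\big(|\p F|+\tau|F|\big)+|G|,
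\end{equation}
where $G$ is the source term. If $F$ is scalar, one absorbs the error by writing $F=e^{\mathsf s}\tilde F$ with $\db\mathsf s=\db F/F$. This is the similarity principle of Carleman, Bers and Vekua \cite{Car39,Ber53,Vek62}, also used in \cite{KSW15}. It has no direct analogue for vectors. However, since $A$ is real and acts componentwise, every \emph{real projection} $F_\theta=F\cdot\theta$ satisfies \eqref{e:idea}, with source $G_\theta$. One projection is not enough, for $G$ is only controlled by the whole of $u$, and $F_\theta$ may be much smaller than $F$.

The main idea is to average over a Gaussian vector $\theta$, and to replace $\log|F|^2$ by
\[
\Phi(F)=\E\log\big(|F_\theta|^2+\delta^2|F|^2\big).
\]
For $\delta=0$ this is, up to a constant, twice the logarithm of the Lie norm, a classical function of pluripotential theory (compare \cite{Lun85}). We show that $\Phi(F)$ is subharmonic up to three terms. The first is a divergence, which we put into the weight as in the similarity principle. The second comes from the error in \eqref{e:idea}, and has size $\delta\tau^{2-2\alpha}$. The third has size $\delta^{-1}|G|^2/|F|^2$. The convexity of the weight supplies a positive term of size $\tau$, so we take $\delta\sim\tau^{2\alpha-1}$. The result is a Carleman estimate with gain $\tau^{1+\alpha}$, in which the weight is corrected by a function of size $o(\tau)$ depending on $u$. Weights adapted to the solution go back, in a different form, to Wolff \cite{Wol92} and Koch--Tataru \cite{KT01}.

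For the evolution problems we take $\HH=L^2(\R_t)$. In the spirit of \cite{Rob91,Tat95,FLL24}, we apply a Fourier multiplier in time. After this, $\p_t$ is an operator of norm $M$, up to an error of size about $e^{-M^{1/s}}$. This error beats the constant $e^{CM^\beta}$ when $s<1+\alpha$.

Section~\ref{s:carleman} contains the Carleman estimate, and Section~\ref{s:smallness} the proof of Theorem~\ref{t:smallness}. Theorems~\ref{t:local} and~\ref{t:global} are proved in Section~\ref{s:uc}, and the applications in Section~\ref{s:appl}. Three technical lemmata are collected in Appendix~\ref{a:tools}.

\section{The Carleman estimate}\label{s:carleman}

\subsection{Toolbox of complex analysis}

We identify $\R^2$ with $\C$ and write $\p=\frac12(\p_1-i\p_2)$ and $\db=\frac12(\p_1+i\p_2)$, so that $\Delta=4\p\db$. Unlabelled norms $\|\cdot\|$ are $L^2$ norms. We use two facts from \cite[Chapter~4]{AIM09}. First, if $\mathsf a$ is bounded and supported in a fixed compact set, its Cauchy transform $\mathsf s=\frac1{\pi z}*\mathsf a$ satisfies
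\begin{equation}\label{e:cauchy}
\db\mathsf s=\mathsf a,\qquad\|\mathsf s\|_{L^\infty}+\|\nabla\mathsf s\|_{L^p}\le C_p\|\mathsf a\|_{L^\infty},\quad1<p<\infty .
\end{equation}
Second, the Beurling transform $\mathcal S$, for which $\mathcal S\db Z=\p Z$ when $Z\in H^1(\C)$, is an isometry of $L^2$ and is bounded on $L^p$ for $1<p<\infty$. By the Marcinkiewicz--Zygmund theorem, its norm on $L^p(\C;\C^n)$ does not depend on $n$.

For vectors $W,X\in\C^N$, we write $\langle X,W\rangle=\sum X_j\overline{W_j}$. We recall Lagrange's identity
\[
|W\wedge X|^2:=|W|^2|X|^2-|\langle X,W\rangle|^2=\sum_{j<k}|W_jX_k-W_kX_j|^2 .
\]
The following is the usual computation of the pull-back of the Fubini--Study form.

\begin{lemma}\label{l:FS}
If $W$ is a smooth map from an open subset of $\C$ to $\C^N\setminus\{0\}$, then
\[
\p\db\log|W|^2=\frac{|W\wedge\p W|^2-|W\wedge\db W|^2}{|W|^4}+2\Re\p\mathsf a,\qquad \mathsf a:=\frac{\langle\db W,W\rangle}{|W|^2}.
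\]
\end{lemma}

\begin{proof}
Let $\mathsf c=\langle\p W,W\rangle/|W|^2$, so that $\p\log|W|^2=\mathsf c+\bar{\mathsf a}$. We have
\[
\db\mathsf c=\frac{\langle\db\p W,W\rangle+|\p W|^2}{|W|^2}-\mathsf c(\mathsf a+\bar{\mathsf c}),\qquad
\p\mathsf a=\frac{\langle\p\db W,W\rangle+|\db W|^2}{|W|^2}-\mathsf a(\mathsf c+\bar{\mathsf a}).
\]
Hence $\db\mathsf c-\p\mathsf a$ is the fraction in the statement. It remains to write $\p\db\log|W|^2=\db\mathsf c+\overline{\p\mathsf a}$.
\end{proof}

\subsection{Statement of the estimates}

\begin{theorem}[Carleman estimate]\label{t:carleman}
Let $A$ be a real symmetric positive definite matrix of class $C^{0,\alpha}$ near $x_0\in\R^2$, and let $\LL=\dv(A\nabla)$. There is a $C^{1,\alpha}$ diffeomorphism $\zeta$ from a neighborhood $\mathcal U$ of $x_0$ onto a disc $D$ centered at $\zeta(x_0)=0$ with the following properties.
\begin{enumerate}
\item If $K_1\subset O\subset\mathcal U$, with $K_1$ compact and $O$ open, there is $\chi\in C^1_c(O;[0,1])$ equal to $1$ near $K_1$ such that $\LL\chi\in L^\infty$.
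\item Let $K\subset D$ be compact, and let $\psi$ be smooth and real near $K$, with $\nabla\psi\neq0$ and $\Delta\psi>0$ on $K$. There are $C,\tau_0>0$, independent of $\HH$, such that the following holds. For all $\tau\ge\tau_0$ and all $u\in H^1(\mathcal U;\HH)$ supported in $\zeta^{-1}(K)$ with $\LL u\in L^2$, there is a real function $\sigma$ with $\|\sigma\|_{W^{1,\infty}}\le\tau^{1-\alpha/2}$ such that
\begin{equation}\label{e:carleman}
\tau^{1+\alpha}\|e^\phi u\|+\tau^\alpha\|e^\phi\nabla u\|\le C\|e^\phi\LL u\|,\qquad\phi=(\tau\psi+\sigma)\circ\zeta .
\end{equation}
\end{enumerate}
\end{theorem}

We deduce it from an estimate for a first order system.

\begin{proposition}[First order estimate]\label{p:first}
Let $\lambda:\C\to\C$ be bounded and uniformly $\alpha$-H\"older, with $\inf\Im\lambda>0$. Let $K\subset\C$ be compact, and let $\psi$ be smooth and real near $K$, with $\Delta\psi>0$ on $K$. There are $C,\tau_0>0$, independent of $\HH$, such that the following holds. For all $\tau\ge\tau_0$ and all $w=(w_1,w_2)\in H^1(\C;\HH^2)$ supported in $K$, there is a real function $\sigma$ with $\|\sigma\|_{W^{1,\infty}}\le\tau^{1-\alpha/2}$ such that
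\begin{equation}\label{e:first}
\tau^\alpha\|e^\phi w\|\le C\|e^\phi(\db w_1+\lambda\,\db w_2)\|,\qquad\phi=\tau\psi+\sigma .
\end{equation}
\end{proposition}

In \eqref{e:first}, the function $\db w_1+\lambda\db w_2$ takes its values in the complexification of $\HH$.

\subsection{From the first order estimate to the Carleman estimate}

\begin{proof}[Proof of Theorem~\ref{t:carleman} from Proposition~\ref{p:first}]
We first pass to harmonic coordinates. Solve $\LL y_j=0$ in a disc of radius $\eps$ centered at $x_0$, with $y_j=x_j$ on the boundary. By rescaling and the Schauder estimates \cite[Section~8.11]{GT01}, $y_j$ is of class $C^{1,\alpha}$ and $|\nabla(y_j-x_j)|\le C\eps^\alpha$. For small $\eps$, the map $y=(y_1,y_2)$ is thus a $C^{1,\alpha}$ diffeomorphism from a neighborhood of $x_0$ onto a neighborhood of a closed disc $\overline B$ centered at $y(x_0)$. In these coordinates,
\[
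\LL=J\dv_y(a\nabla_y),\qquad J=|\det Dy|,\quad a=J^{-1}Dy\,A\,(Dy)^T\in C^{0,\alpha},\quad\sum_j\p_{y_j}a^{jk}=0 .
\]
The last identity expresses $\LL y_k=0$. It implies that $\dv(a\nabla v)=\sum a^{jk}\p_{y_j}\p_{y_k}v$ for $v\in H^2(B)$. Property~1 follows by taking $\chi$ smooth in the variable $y$.

Since $a$ is continuous, the operator $\sum a^{jk}\p_{y_j}\p_{y_k}$ is an isomorphism from $H^2(B)\cap H_0^1(B)$ onto $L^2(B)$ \cite[Theorem~9.15 and Lemma~9.17]{GT01}. By uniqueness of weak solutions, every $u\in H^1_0(B)$ with $\LL u\in L^2$ therefore belongs to $H^2(B)$ in the variable $y$, and $\|u\|_{H^2}\le C\|\LL u\|$. Summing over an orthonormal basis extends this to $\HH$-valued functions.

We now use the theorem of Korn and Lichtenstein (see \cite{Che55}): a $C^{0,\alpha}$ metric in the plane has local isothermal coordinates of class $C^{1,\alpha}$. It provides a coordinate $\zeta$ on a neighborhood $\mathcal U\Subset y^{-1}(B)$ of $x_0$ such that the functions $e_j=\p_\zeta y_j\in C^{0,\alpha}(\overline D)$ satisfy $\Re(e_j\bar e_k)=\mu a^{jk}$, with $\mu$ positive and continuous. Moreover $\Im(\bar e_1e_2)=-\frac14\det(\p y/\p\zeta)$ does not vanish. Replacing $\zeta$ by $\bar\zeta$ if needed, we may assume that $\lambda:=e_2/e_1$ has positive imaginary part. We extend $\lambda$ to $\C$ by composing it with the projection onto $\overline D$.

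Let $u$ be as in Property~2 and set $w_j=\p_{y_j}u$. Viewed as functions of $\zeta$, they belong to $H^1$, are supported in $K$, and satisfy
\[
e_1\db w_1+e_2\db w_2=\sum_{j,k}e_j\bar e_k\,\p_{y_j}\p_{y_k}u=\mu J^{-1}\LL u .
\]
Proposition~\ref{p:first} gives $\sigma$ such that $\tau^\alpha\|e^\phi\nabla u\|\le C\|e^\phi\LL u\|$. Finally, in the variable $\zeta$,
\[
0=\int\dv\big(e^{2\phi}|u|^2\nabla\psi\big)=\int e^{2\phi}\big(2\nabla\phi\cdot\nabla\psi+\Delta\psi\big)|u|^2+2\int e^{2\phi}(u,\nabla\psi\cdot\nabla u)_\HH .
\]
For large $\tau$ we have $2\nabla\phi\cdot\nabla\psi+\Delta\psi\ge c\tau$ on $K$. Hence $\tau\|e^\phi u\|\le C\|e^\phi\nabla u\|$, and \eqref{e:carleman} follows.
\end{proof}

\subsection{Proof of the first order estimate}

Fix a compact neighborhood $K'$ of $K$ on which $\Delta\psi>0$. It is enough to treat $\HH=\R^n$ and smooth functions $w$ supported in $K'$, with constants independent of $n$. Indeed, a general $w$ is a limit in $H^1$ of smooth functions supported in $K'$ with finite dimensional range. By the Arzel\`a--Ascoli theorem, the corresponding functions $\sigma$ converge locally uniformly along a subsequence, and \eqref{e:first} passes to the limit.

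We set
\begin{equation}\label{e:param}
\delta=c_1\tau^{2\alpha-1},\qquad \ell=\log(1/\delta),\qquad L=\tau^{\alpha/8},
\end{equation}
where $c_1\in(0,1/2]$ is chosen at the end. The constants $c,C$ below depend only on $\alpha,\lambda,\psi,K'$, and not on $c_1$. The parameter $\tau$ is assumed large, depending also on $c_1$. In particular $\delta\le1/2$ and $\ell\le2\log\tau$. We fix a smooth nonnegative compactly supported function $\varrho$ of integral $1$, and write $\varrho_\tau(z)=\tau^2\varrho(\tau z)$.

\subsubsection{Smoothing the coefficient}

The function $\lambda_\tau=\varrho_\tau*\lambda$ satisfies $|\lambda-\lambda_\tau|\le C\tau^{-\alpha}$, $|\nabla\lambda_\tau|\le C\tau^{1-\alpha}$ and $\Im\lambda_\tau\ge c$. Define
\[
F=w_1+\lambda_\tau w_2,\qquad G=\db w_1+\lambda\,\db w_2,
\]
with values in $\C^n$. Then $|F|$ and $|w|$ are comparable, and
\[
\db F=G+(\lambda_\tau-\lambda)\db w_2+(\db\lambda_\tau)w_2 .
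\]
For $X\in\C^n$ and $\theta\in\R^n$, write $X_\theta=\sum X_j\theta_j$. Because $\theta$ is real, $(w_2)_\theta=\Im F_\theta/\Im\lambda_\tau$. Hence $|(w_2)_\theta|\le C|F_\theta|$ and $|\nabla(w_2)_\theta|\le C(|\p F_\theta|+|\db F_\theta|+\tau|F_\theta|)$. After absorbing the term $C\tau^{-\alpha}|\db F_\theta|$, we obtain
\begin{equation}\label{e:proj}
|\db F_\theta|\le2|G_\theta|+\eta\big(|\p F_\theta|+\tau|F_\theta|\big)\quad\text{for all }\theta\in\R^n,\qquad\eta:=C\tau^{-\alpha}.
\end{equation}
Taking the $\ell^2$ norm over an orthonormal basis, we also get
\begin{equation}\label{e:vec}
|\db F|\le2|G|+\eta\big(|\p F|+\tau|F|\big).
\end{equation}

\subsubsection{The Gaussian average}

Let $\theta$ now be a standard Gaussian vector in $\R^n$. For $X\in\C^n\setminus\{0\}$, set
\[
\Phi(X)=\E\log\big(|X_\theta|^2+\delta^2|X|^2\big).
\]
This function is smooth, and $e^{\Phi/2}$ is positively homogeneous of degree one. Extended by $0$ at the origin, $e^{\Phi/2}$ is therefore Lipschitz. By Lemma~\ref{l:gauss},
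\begin{equation}\label{e:norm}
c|X|\le e^{\Phi(X)/2}\le C|X| .
\end{equation}

\begin{lemma}\label{l:curv}
On the open set $\{F\neq0\}$ we have $\p\db\,\Phi(F)=\mathsf K+2\Re\p\mathsf a$, where $\mathsf K$ and $\mathsf a$ are smooth and
\begin{align}
|F|^2\,\mathsf K&\ge-C\delta^{-1}|G|^2-C\delta\eta^2\big(|\p F|^2+\tau^2|F|^2\big),\label{e:K}\\
|F|\,|\mathsf a|&\le C\ell\,|\db F| .\label{e:a}
\end{align}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:FS} to $W=(F_\theta,\delta F)$, with values in $\C^{1+n}$, and take expectations. Since $|W|\ge\delta|F|$, all derivatives grow at most polynomially in $\theta$, and they commute with $\E$. This gives the identity, with
\[
\mathsf K=\E\,\frac{|W\wedge\p W|^2-|W\wedge\db W|^2}{|W|^4},\qquad\mathsf a=\E\,\frac{\langle\db W,W\rangle}{|W|^2}.
\]
We have $|\mathsf a|\le\E\big(|\db F_\theta|/|W|\big)+|\db F|/|F|$, so \eqref{e:a} follows from Lemma~\ref{l:gauss}.

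To prove \eqref{e:K}, note that Lagrange's identity gives, for $X\in\C^n$,
\[
|W\wedge(X_\theta,\delta X)|^2=\delta^2|F_\theta X-X_\theta F|^2+\delta^4|F\wedge X|^2 .
\]
Taking $X=\db F$, then $X=\p F$, we deduce
\begin{align*}
|W\wedge\db W|^2&\le2\delta^2|F|^2|\db F_\theta|^2+2\delta^2|W|^2|\db F|^2,\\
\delta^2|F|^2|\p F_\theta|^2&\le2|W\wedge\p W|^2+2\delta^2|W|^2|\p F|^2 .
\end{align*}
By \eqref{e:proj}, $|\db F_\theta|^2\le12|G_\theta|^2+3\eta^2|\p F_\theta|^2+3\eta^2\tau^2|W|^2$. Together with \eqref{e:vec}, these three inequalities yield
\[
|W\wedge\db W|^2\le12\eta^2|W\wedge\p W|^2+C\delta^2|F|^2|G_\theta|^2+C\delta^2|W|^2\big(|G|^2+\eta^2|\p F|^2+\eta^2\tau^2|F|^2\big).
\]
For large $\tau$ we have $12\eta^2\le1$, so the first term on the right is dominated by the positive term in $\mathsf K$. Thus
\[
\mathsf K\ge-C\delta^2|F|^2\,\E\frac{|G_\theta|^2}{|W|^4}-C\delta^2\big(|G|^2+\eta^2|\p F|^2+\eta^2\tau^2|F|^2\big)\,\E\frac1{|W|^2}.
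\]
By Lemma~\ref{l:gauss}, the two expectations are bounded by $C\delta^{-3}|G|^2|F|^{-4}$ and $C\delta^{-1}|F|^{-2}$ respectively. This proves \eqref{e:K}.
\end{proof}

\subsubsection{Choice of the weight}

Only a bounded part of $\mathsf a$ can go into the weight. We write $\mathsf a=\mathsf a_1+\mathsf a_2$ on $\{F\neq0\}$, where $\mathsf a_1=\mathsf a$ on the set $\{F\ne0,\ |\db F|\le L\eta\tau|F|\}$ and $\mathsf a_1=0$ on the rest of $\C$. By \eqref{e:a} and \eqref{e:param},
\[
\|\mathsf a_1\|_{L^\infty}\le C\ell L\eta\tau\le\tau^{1-3\alpha/4}.
\]
Where $\mathsf a_2\neq0$ we have $\eta\tau|F|\le|\db F|/L\le|\db F|/4$. There, \eqref{e:vec} implies either $|\db F|\le8|G|$ or $|\db F|\le2\eta|\p F|$. In the second case $|\p F|\ge L\tau|F|/2$. Hence
\begin{equation}\label{e:a2}
|F|\,|\mathsf a_2|\le C\ell\big(|G|+\eta|\p F|\one_{\mathcal E}\big),\qquad\mathcal E:=\{|\p F|\ge L\tau|F|/2\}.
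\end{equation}

Let $\mathsf s$ be the Cauchy transform of $\mathsf a_1$, and define
\[
\sigma=-\varrho_\tau*\Re\mathsf s,\qquad\phi=\tau\psi+\sigma .
\]
We use \eqref{e:cauchy} with $p=16/\alpha$. H\"older's inequality gives $\|\nabla\sigma\|_{L^\infty}\le C\tau^{2/p}\|\nabla\mathsf s\|_{L^p}\le C\tau^{1-5\alpha/8}$. Morrey's inequality gives $\|\sigma+\Re\mathsf s\|_{L^\infty}\le C\tau^{2/p-1}\|\nabla\mathsf s\|_{L^p}\le C\tau^{-5\alpha/8}$. For large $\tau$, we thus have
\begin{equation}\label{e:sigma}
\|\sigma\|_{W^{1,\infty}}\le\tau^{1-\alpha/2},\qquad\|\sigma+\Re\mathsf s\|_{L^\infty}\le1,\qquad|\nabla\phi|\le C\tau\ \text{ on }K'.
\end{equation}
Finally, set
\[
\Xi=\Phi(F)+2\tau\psi-2\Re\mathsf s,\qquad h=e^{\Xi/2},\qquad Z=e^\phi F,\qquad k=e^\phi|G|,
\]
with $h=0$ where $F=0$. The function $h$ is continuous, compactly supported and belongs to $H^1$. By \eqref{e:norm} and \eqref{e:sigma}, $c|Z|\le h\le C|Z|$.

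\subsubsection{End of the proof of Proposition~\ref{p:first}}

Since $\db\mathsf s=\mathsf a_1$, Lemma~\ref{l:curv} gives, in the sense of distributions on $\{F\ne0\}$,
\[
\p\db\,\Xi=\mathsf K+\frac\tau2\Delta\psi+2\Re\p\mathsf a_2 .
\]
For $\eps>0$ we test this against $\chi_\eps=(h^2-\eps^2)_+$. This function belongs to $H^1$, has compact support in $\{F\neq0\}$, and satisfies $\p\chi_\eps=h^2\,\p\Xi\,\one_{h>\eps}$. We obtain
\[
\int_{h>\eps}h^2|\p\Xi|^2+\frac\tau2\int\chi_\eps\Delta\psi=-\int\chi_\eps\mathsf K+2\Re\int_{h>\eps}h^2\mathsf a_2\,\p\Xi .
\]
We use $2|\mathsf a_2||\p\Xi|\le\frac12|\p\Xi|^2+2|\mathsf a_2|^2$ and $h^2|\p\Xi|^2=|\nabla h|^2$, and let $\eps\to0$. As $\nabla h=0$ almost everywhere on $\{h=0\}$, this gives
\begin{equation}\label{e:main}
\frac12\|\nabla h\|^2+c\tau\|h\|^2\le\int_{F\neq0}h^2\max(-\mathsf K,0)+2\int_{F\neq0}h^2|\mathsf a_2|^2 .
\end{equation}

It remains to estimate the right-hand side. By \eqref{e:sigma} and \eqref{e:vec},
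\begin{equation}\label{e:Z}
\big|\p Z-e^\phi\p F\big|\le C\tau|Z|,\qquad|\db Z|\le\eta|\p Z|+C\tau h+2k .
\end{equation}
Since $\|\p Z\|=\|\db Z\|$ and $\eta\le1/2$, it follows that $\|e^\phi\p F\|\le C(\tau\|h\|+\|k\|)$. Then \eqref{e:K} yields
\begin{equation}\label{e:main1}
\int_{F\neq0}h^2\max(-\mathsf K,0)\le C\delta^{-1}\|k\|^2+C\delta\eta^2\tau^2\|h\|^2\le C\delta^{-1}\|k\|^2+Cc_1\tau\|h\|^2 .
\end{equation}
On $\mathcal E$, for $L$ large, the first inequality in \eqref{e:Z} gives $|\p Z|\ge\frac12e^\phi|\p F|\ge cL\tau h$. We apply Lemma~\ref{l:excess} with $p=2+16/\alpha$, for which $L^{2-p}\tau^2=1$. It shows that
\[
\int_{\mathcal E}e^{2\phi}|\p F|^2\le C\big(\|\nabla h\|^2+\|k\|^2+\|h\|^2\big).
\]
With \eqref{e:a2}, we deduce
\begin{equation}\label{e:main2}
\int_{F\neq0}h^2|\mathsf a_2|^2\le C\ell^2\|k\|^2+C\ell^2\eta^2\big(\|\nabla h\|^2+\|h\|^2\big).
\end{equation}
We now fix $c_1$ so small that the last term of \eqref{e:main1} is absorbed in \eqref{e:main}. Since $\ell\eta\to0$ as $\tau\to\infty$, the last term of \eqref{e:main2} is absorbed as well. As $\ell^2\le C\delta^{-1}$, we are left with
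\[
\tau\|h\|^2\le C\delta^{-1}\|k\|^2=Cc_1^{-1}\tau^{1-2\alpha}\|k\|^2 .
\]
This is \eqref{e:first}, because $h$ is comparable to $e^\phi|w|$. \qed

\section{Propagation of smallness}\label{s:smallness}

In this section we prove Theorem~\ref{t:smallness}. For $u$ satisfying \eqref{e:ineq}, we write
\[
S=\|u\|_{H^1(\M)}+\|f\|,\qquad\eps=\|u\|_{L^2(\omega)}+\|f\|\le S .
\]
We call an open set $O\subset\M$ \emph{good} if there are $C>0$ and $\vartheta\in(0,1)$, independent of $\HH,M,f,u$, such that $\|u\|_{H^1(O)}\le e^{CM^\beta}\eps^\vartheta S^{1-\vartheta}$. Since $\eps\le S$, finite unions of good sets are good. We have to show that every point has a good neighborhood.

Small discs compactly contained in the interior part of $\omega$ are good. Indeed, multiplying $\Lap u$ by $\chi^2u$, for a cutoff $\chi$ supported in $\omega$, and using $2(1-\beta)\le1$, we get the Caccioppoli inequality $\|\chi\nabla u\|^2\le CM\eps^2$.

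\subsection{Interior points}

Let $x_0$ be an interior point and let $\zeta:\mathcal U\to D$ be given by Theorem~\ref{t:carleman}. For $\zeta_1\in D$, denote by $D_R$ the set $\{|\zeta-\zeta_1|<R\}$.

\begin{lemma}\label{l:double}
If $\overline{D_{4R}}\subset D$ and $D_R$ is good, then $D_{2R}$ is good.
\end{lemma}

\begin{proof}
Take $\psi=|\zeta-\zeta_1|^{-1}$, for which $\nabla\psi\ne0$ and $\Delta\psi=|\zeta-\zeta_1|^{-3}>0$. Let $\chi$ be a cutoff as in Theorem~\ref{t:carleman}, supported in $\{R/2<|\zeta-\zeta_1|<4R\}$ and equal to $1$ on $\{3R/4\le|\zeta-\zeta_1|\le3R\}$. We have
\[
\LL(\chi u)=\chi\LL u+2A\nabla\chi\cdot\nabla u+u\LL\chi\in L^2 .
\]
By \eqref{e:ineq},
\[
|\LL(\chi u)|\le CM|\chi u|+CM^{1-\beta}|\nabla(\chi u)|+Cf+CM(|u|+|\nabla u|)\one_{D_R\cup(D_{4R}\setminus D_{3R})} .
\]
We apply \eqref{e:carleman} to $\chi u$, with $\tau\ge\tau_1:=C_1M^\beta$ and $C_1$ large. Since $(1+\alpha)\beta=1$ and $\alpha\beta=1-\beta$, the first two terms on the right are absorbed, and $M\le\tau^2$. We have $\psi\le2/R$ on the support of $\chi$, $\psi\ge1/(2R)$ on $D_{2R}$, and $\psi\le1/(3R)$ outside $D_{3R}$. Setting $X=\|u\|_{H^1(D_R)}+\|f\|\le S$, we obtain
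\[
\|u\|_{H^1(D_{2R}\setminus D_R)}\le C\tau^2e^{2\tau^{1-\alpha/2}}\big(e^{3\tau/(2R)}X+e^{-\tau/(6R)}S\big).
\]
The correction $\sigma$, which depends on $u$ and $\tau$, has disappeared. After increasing $C_1$, we have
\[
\|u\|_{H^1(D_{2R})}\le e^{C\tau}X+e^{-c\tau}S\qquad\text{for all }\tau\ge\tau_1 .
\]
We choose $\tau=\tau_1+(C+c)^{-1}\log(S/X)$, or let $\tau\to\infty$ if $X=0$. This gives $\|u\|_{H^1(D_{2R})}\le2e^{C\tau_1}X^{\vartheta'}S^{1-\vartheta'}$ with $\vartheta'=c/(C+c)$. Since $D_R$ is good and $\|f\|\le\eps^\vartheta S^{1-\vartheta}$, the lemma follows.
\end{proof}

Let $\mathcal O$ be the set of interior points which have a good neighborhood. It is open and nonempty. Let $x_0$ be an interior point in its closure, and let $R_0$ be the radius of $D$. Choose $\zeta_1\in\zeta(\mathcal O\cap\mathcal U)$ with $0<|\zeta_1|<R_0/10$, and $R\le|\zeta_1|$ such that $D_R$ is good. As long as $R\le|\zeta_1|$, Lemma~\ref{l:double} allows us to double $R$. After finitely many steps we reach a good disc containing $0$, so that $x_0\in\mathcal O$. By connectedness, $\mathcal O$ is the whole interior of $\M$. This proves \eqref{e:interp}.

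\subsection{Boundary points}

Let $x_0\in\p\M$. We claim that there is a $C^{1,\alpha}$ chart from a neighborhood of $x_0$ onto a half disc $D^+$ in which $A=\gamma\,\mathrm{Id}$, with $\gamma\in C^{0,\alpha}$. Start from any boundary chart, extend $A$ across the boundary as a H\"older matrix, and pass to isothermal coordinates. Then $A$ is scalar, and $\M$ is locally one side of a $C^{1,\alpha}$ curve. Choose a $C^{1,\alpha}$ Jordan domain on that side which shares with $\M$ a boundary arc around $x_0$, and map it conformally onto a half plane, with $x_0$ sent to $0$. The matrix $A$ remains scalar. By the Kellogg--Warschawski theorem \cite[Theorems~3.5 and~3.6]{Pom92}, this map is a $C^{1,\alpha}$ diffeomorphism up to the boundary near $x_0$. This proves the claim.

We extend $\gamma$ and $f$ evenly to the full disc. We extend $u$ oddly in the Dirichlet case and evenly in the Neumann case. The extension of $\gamma$ is H\"older. The extension of $u$ belongs to $H^1$ and satisfies \eqref{e:ineq} for the operator $\gamma^{-1}\dv(\gamma\nabla)$, with $CM$ and $Cf$ in place of $M$ and $f$. We apply \eqref{e:interp} in the disc, with a good subset of the interior of $D^+$ as observation set. This shows that $x_0$ has a good neighborhood.

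If $\M$ is compact, it is therefore good. This means that $S\le e^{CM^\beta}\eps^\vartheta S^{1-\vartheta}$, which implies \eqref{e:compact}. Theorem~\ref{t:smallness} is proved. \qed

\section{The unique continuation theorems}\label{s:uc}

\begin{proof}[Proof of Theorem~\ref{t:global}]
We may assume that $s>1$, and we fix $s<s_1<s_2<1+\alpha$. Let $K\subset\M$ be compact and $t_0\in I$. We show that $u=0$ on $K$ for $t$ near $t_0$, and we take $t_0=0$. Replacing $\M$ by a relatively compact connected open subset which contains $K$ and meets $\omega$, we may assume that all coefficients are bounded and that $u\in H^{-1}_\loc(I;H^1(\M))$.

Choose $T_0>0$ with $[-3T_0,3T_0]\subset I$, and cutoffs of class $\G^s$ as follows: $\chi$ is supported in $(-2T_0,2T_0)$ and equals $1$ on $[-T_0,T_0]$, while $\tilde\chi$ is supported in $(-3T_0,3T_0)$ and equals $1$ on $[-2T_0,2T_0]$. For a large parameter $\kappa$, set
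\[
v=e^{-\kappa t^2}\chi(t)u,\qquad U=\mathsf m\,v,\qquad\mathsf m=e^{-|D_t|^{1/s_1}},\qquad M=\kappa^{s_2}.
\]
We regard $U$ as a function of $x$ with values in $\HH=L^2(\R_t;\C)$. It vanishes on $\omega$. Multiplication by $e^{-\kappa t^2}\chi$ has norm at most $C\kappa$ on $H^{-1}(\R)$, so $\|U\|_{H^1(\M;\HH)}\le C\kappa$. Here and below, constants may depend on $u$ but not on $\kappa$.

The equation for $u$ gives
\[
\Lap v=-i\rho\big(\p_tv+2\kappa t\tilde\chi v-e^{-\kappa t^2}\chi'u\big)-\tilde\chi\,b\cdot\nabla v-\tilde\chi qv .
\]
We apply $\mathsf m$, which commutes with $\Lap$ and $\rho$, and we estimate the $\HH$ norm of each term at almost every $x$. Let $n(x)=\|\tilde\chi u(\cdot,x)\|_{H^{-1}(\R)}$, which belongs to $L^2(\M)$. By Lemma~\ref{l:gevrey},
\[
|\mathsf m(t\tilde\chi v)|+|\mathsf m(\tilde\chi qv)|\le C|U|,\qquad|\mathsf m(\tilde\chi\,b\cdot\nabla v)|\le C|\nabla U| .
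\]
Since $|t|\ge T_0$ on the support of $\chi'$, we have $|\mathsf m(e^{-\kappa t^2}\chi'u)|\le C\kappa e^{-\kappa T_0^2}n$. Splitting the time frequencies at $M$, we get
\[
|\p_tU|\le M|U|+C\kappa\,n\sup_{|\xi|\ge M}\big(\xi^2e^{-|\xi|^{1/s_1}}\big)\le M|U|+C\kappa e^{-\kappa T_0^2}n,
\]
because $s_2>s_1$. As $\kappa\le M$, we have obtained
\[
|\Lap U|\le CM|U|+C|\nabla U|+C\kappa e^{-\kappa T_0^2}n .
\]
We apply \eqref{e:interp}. Since $s_2<1+\alpha$, we have $M^\beta=o(\kappa)$, and hence
\begin{equation}\label{e:Usmall}
\|U\|_{L^2(K;\HH)}\le e^{-\vartheta T_0^2\kappa+o(\kappa)},\qquad\kappa\to\infty .
\end{equation}

It remains to remove the multiplier. Choose $T_1>0$ with $4T_1^2<\vartheta T_0^2$, and let $\xi\in\G^s(\R)$ be real and supported in $(-T_1,T_1)$. Since $\chi=1$ there,
\[
\int u(t,x)\xi(t)\,dt=\int U(t,x)\,\mathsf m^{-1}\big(e^{\kappa t^2}\xi\big)(t)\,dt .
\]
Cauchy's estimates on discs of radius $T_1$ give $|\p_t^je^{\kappa t^2}|\le j!\,T_1^{-j}e^{4\kappa T_1^2}$ for $|t|\le T_1$. By the Leibniz formula, $|\p_t^j(e^{\kappa t^2}\xi)|\le Ce^{4\kappa T_1^2}R^jj!^s$, with $C$ and $R$ independent of $\kappa$. Lemma~\ref{l:gevrey} then gives $\|\mathsf m^{-1}(e^{\kappa t^2}\xi)\|\le Ce^{4\kappa T_1^2}$. Letting $\kappa\to\infty$ and using \eqref{e:Usmall}, we find that $\int u(t,\cdot)\xi(t)\,dt=0$ on $K$. Such functions $\xi$ are dense in $C_c^\infty(-T_1,T_1)$, so $u=0$ on $(-T_1,T_1)\times K$.
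\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:local}]
Let $V'\subset V$ be a disc centered at $x_0$. Since $\nabla_x\Psi(t_0,x_0)\ne0$, there is $x_1\in V'$ with $\Psi(t_0,x_1)>0$. By continuity, $\Psi>0$ on $I'\times\omega$, for an open interval $I'\ni t_0$ and a neighborhood $\omega\subset V'$ of $x_1$. Theorem~\ref{t:global}, applied with $\M=V'$, $g=A^{-1}$ and $\varphi=1$, shows that $u=0$ on $W=I'\times V'$.
\end{proof}

\section{The spectral inequality and the applications}\label{s:appl}

In this section, $L^2$ norms are taken with respect to the measure $\rho\varphi$.

\begin{proof}[Proof of Theorem~\ref{t:spectral}]
Assume that $\|v\|=1$ and set $\eps=\|v\|_{L^2(\omega)}$. Fix a nonempty open set $\omega'\Subset\omega$. Consider the function
\[
U=\big((2\Lambda)^{-n}\mathsf L^nv\big)_{n\ge0},
\]
with values in $\HH=\ell^2(\N;\C)$. Since $\|\mathsf L^nv\|\le\Lambda^n$, it belongs to $H^1(\M;\HH)$, and it satisfies the boundary condition. The operator $\mathsf L$ acts on $U$ as $2\Lambda$ times a shift, so that $|\Lap U|\le C\Lambda|U|$ pointwise. By \eqref{e:compact}, for every $N\in\N$,
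\[
e^{-C\Lambda^\beta}\le\|U\|_{L^2(\omega')}\le\sum_{n\le N}\|\mathsf L^nv\|_{L^2(\omega')}+2^{-N}.
\]
We choose $N\le C'\Lambda^\beta$ so that the last term is at most half of the left-hand side.

To estimate the sum, consider the entire function $Y(t)=\cos(t\sqrt{\mathsf L})v$, which satisfies $\|Y(t)\|\le e^{|t|\sqrt\Lambda}$. The wave equation associated with $\mathsf L$ has finite speed of propagation; this only requires bounded measurable coefficients \cite{Sik04}. There is thus $t_1>0$ such that $Y(t)=\cos(t\sqrt{\mathsf L})(\one_\omega v)$ on $\omega'$ for real $|t|\le t_1$. In particular, $\|Y(t)\|_{L^2(\omega')}\le\eps$ for these $t$. We apply the two constants theorem to the subharmonic function $\log\|Y(t)\|_{L^2(\omega')}$, in both halves of the disc $|t|<t_1$. It gives an absolute constant $\vartheta_0>0$ such that
\[
\|Y(t)\|_{L^2(\omega')}\le\eps^{\vartheta_0}e^{t_1\sqrt\Lambda},\qquad t\in\C,\ |t|\le t_1/2 .
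\]
Since $\mathsf L^nv=(-1)^nY^{(2n)}(0)$, Cauchy's estimates yield
\[
\sum_{n\le N}\|\mathsf L^nv\|_{L^2(\omega')}\le\eps^{\vartheta_0}e^{t_1\sqrt\Lambda}\sum_{n\le N}(2n)!\,(2/t_1)^{2n}\le\eps^{\vartheta_0}e^{C\Lambda^\beta\log\Lambda}.
\]
Hence $\eps\ge e^{-C\Lambda^\beta\log\Lambda}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:heat}]
We use the Lebeau--Robbiano theorem in the form given by L.~Miller \cite{Mil10}. It states that, if $0<\beta'<1$ and $\|v\|\le Ce^{C\Lambda^{\beta'}}\|v\|_{L^2(\omega)}$ on the range of $\one_{[0,\Lambda]}(\mathsf L)$ for all $\Lambda$, then
\[
\|e^{-T\mathsf L}v\|^2\le e^{C'T^{-\beta'/(1-\beta')}}\int_0^T\|e^{-t\mathsf L}v\|_{L^2(\omega)}^2\,dt,\qquad v\in L^2(\M),\ 0<T\le1 .
\]
Theorem~\ref{t:spectral} allows any $\beta'\in(\beta,1)$, and $\beta/(1-\beta)=1/\alpha$. The corollary is the dual form of this observability inequality.
\end{proof}

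\begin{proof}[Proof of Corollary~\ref{c:schr}]
By duality, it suffices to show that a solution $u\in C([0,T];L^2)$ of $i\p_tu-\mathsf Lu+\bar qu=0$ which vanishes on $(0,T)\times\omega$ is zero. The equation shows that $(1+\mathsf L)u\in H^{-1}((0,T);L^2)$, and hence $u\in H^{-1}((0,T);H^1)$. Moreover $i\rho\p_tu+\Lap u+\rho\bar qu=0$. We conclude with Theorem~\ref{t:global}, applied in the interior of $\M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:wave}]
The operator $\mathcal A(u_0,u_1)=(u_1,-\mathsf Lu_0-\mathsf du_1)$ generates a contraction semigroup on $H_0^1\times L^2$, equipped with the energy norm. It is invertible and has compact resolvent. Let $\mu\in\R$ and $(i\mu-\mathcal A)\mathbf u=\mathbf f$, with $\mathbf u=(u_0,u_1)$ and $\mathbf f=(f_0,f_1)$. Then
\[
u_1=i\mu u_0-f_0,\qquad\mathsf Lu_0=(\mu^2-i\mu\mathsf d)u_0+f_1+(i\mu+\mathsf d)f_0,\qquad\|\sqrt{\mathsf d}\,u_1\|^2\le\|\mathbf f\|\|\mathbf u\| .
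\]
The first and third relations, and \eqref{e:compact} with $M=C(1+\mu^2)$, give
\[
|\mu|\,\|u_0\|_{L^2(\omega)}\le C\big(\|\mathbf f\|+\|\mathbf f\|^{1/2}\|\mathbf u\|^{1/2}\big),\qquad\|\mathbf u\|\le Ce^{C|\mu|^{2\beta}}\big(\|u_0\|_{L^2(\omega)}+\|\mathbf f\|\big).
\]
Therefore $\mathcal A$ has no spectrum on $i\R$, and $\|(i\mu-\mathcal A)^{-1}\|\le Ce^{C|\mu|^{2\beta}}$. By the theorem of Batty and Duyckaerts \cite{BD08}, such a bound implies $\|e^{t\mathcal A}\mathcal A^{-1}\|\le C(\log(2+t))^{-1/(2\beta)}$. This is the claim.
\end{proof}

\appendix
\section{Tools}\label{a:tools}

\subsection{Gaussian integrals}

\begin{lemma}\label{l:gauss}
Let $\theta$ be a standard Gaussian vector in $\R^n$. Let $F,X\in\C^n$ with $F\neq0$, let $0<\delta\le1/2$, and set $\mathsf w^2=|F_\theta|^2+\delta^2|F|^2$. With an absolute constant $C$,
\[
\Big|\E\log\frac{\mathsf w^2}{|F|^2}\Big|\le C,\qquad\E\frac1{\mathsf w^2}\le\frac C{\delta|F|^2},\qquad\E\frac{|X_\theta|^2}{\mathsf w^4}\le\frac{C|X|^2}{\delta^3|F|^4},\qquad\E\frac{|X_\theta|}{\mathsf w}\le C\log\Big(\frac1\delta\Big)\frac{|X|}{|F|}.
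\]
\end{lemma}

\begin{proof}
We may assume that $|F|=|X|=1$. One of the real vectors $\Re F$ and $\Im F$ has norm at least $1/\sqrt2$. Let $e$ be its direction and let $\xi=\theta\cdot e$, a standard real Gaussian variable. Then $\mathsf w^2\ge\frac12(\xi^2+\delta^2)$. Since the component of $\theta$ orthogonal to $e$ is centered and independent of $\xi$, we have $\E\big(|X_\theta|^2\mid\xi\big)\le1+\xi^2$. The last three bounds thus follow from
\[
\E\frac1{\xi^2+\delta^2}\le\frac C\delta,\qquad\E\frac{1+\xi^2}{(\xi^2+\delta^2)^2}\le\frac C{\delta^3},\qquad\E\Big(\frac{1+\xi^2}{\xi^2+\delta^2}\Big)^{1/2}\le C\log\frac1\delta .
\]
For the first one, Jensen's inequality gives $\E\log(\xi^2/2)\le\E\log\mathsf w^2\le\log(1+\delta^2)$.
\end{proof}

\subsection{The set where the gradient is large}

\begin{lemma}\label{l:excess}
Let $p\ge4$ and $C_0>0$. There are $\eta_0,C>0$ such that the following holds for all $n\ge1$ and $\tau,L>0$. Assume that $Z\in H^1(\C;\C^n)$, $0\le h\in H^1(\C)$ and $0\le k\in L^2(\C)$ satisfy
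\[
|Z|\le C_0h,\qquad|\db Z|\le\eta_0|\p Z|+C_0\tau h+k .
\]
Then
\[
\int_{\{|\p Z|\ge L\tau h\}}|\p Z|^2\le C\big(\|\nabla h\|^2+\|k\|^2+L^{2-p}\tau^2\|h\|^2\big).
\]
\end{lemma}

\begin{proof}
By a dilation we may assume that $\tau=1$. Let $\Q$ be a unit square, and $\Q^*$ the concentric square of side $3$. Let $m$ be the mean of $h$ on $\Q^*$, and $\mathsf D=\|\nabla h\|_{L^2(\Q^*)}$. The Sobolev--Poincar\'e inequality gives $\|h-m\|_{L^p(\Q^*)}\le C\mathsf D$.

Take $\chi\in C_c^\infty(\Q^*;[0,1])$ equal to $1$ on $\Q$, and set $Y=\chi Z$. Then $|\db Y|\le\eta_0|\p Y|+(Ch+k)\one_{\Q^*}$. Splitting the vector $\db Y$ in proportion to these three terms, we can write
\[
\db Y=\nu\,\p Y+k_1+k_2,\qquad|k_1|\le Ch\one_{\Q^*},\quad|k_2|\le k\one_{\Q^*},
\]
where $\nu$ is a measurable matrix of operator norm at most $\eta_0$. If $\eta_0$ is small, the Neumann series for $(1-\mathcal S\nu)^{-1}$ converges both on $L^2$ and on $L^p$. Hence $\p Y=V_1+V_2$ with $V_j=(1-\mathcal S\nu)^{-1}\mathcal Sk_j$, and
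\[
\|V_1\|_{L^p}\le C(m+\mathsf D),\qquad\|V_2\|_{L^2}\le C\|k\|_{L^2(\Q^*)} .
\]
Consider a point of $\Q$ where $|\p Z|\ge Lh$. Either $|\p Z|\le2|V_2|$, or else $|\p Z|\le2|V_1|$. In the second case, $|V_1|\ge Lm/4$ or $h<m/2$. Therefore
\[
\int_{\Q\cap\{|\p Z|\ge Lh\}}|\p Z|^2\le4\|V_2\|^2+4\int_{\Q\cap\{|V_1|\ge Lm/4\}}|V_1|^2+4\int_{\Q\cap\{h<m/2\}}|V_1|^2 .
\]
If $\mathsf D\ge m$, the last two integrals are at most $C\mathsf D^2$. If $\mathsf D<m$, then $\|V_1\|_{L^p}\le Cm$, and the first of them is at most $(Lm/4)^{2-p}\|V_1\|_{L^p}^p\le CL^{2-p}m^2$. Moreover, Chebyshev's inequality in $L^4$ gives $|\Q\cap\{h<m/2\}|\le C(\mathsf D/m)^4$. The second integral is then at most $\|V_1\|^2_{L^4(\Q)}\,C(\mathsf D/m)^2\le C\mathsf D^2$. We conclude by summing over a tiling of $\C$ by unit squares, using $m^2\le C\|h\|_{L^2(\Q^*)}^2$.
\end{proof}

\subsection{A lemma on the Gevrey multiplier}

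\begin{lemma}\label{l:gevrey}
Let $1<s<s_1$ and $\mathsf m=e^{-|D_t|^{1/s_1}}$, and let $J$ be a bounded interval. Let $a\in C^\infty(\R;L^\infty(\M))$ be supported in $J$, with $\|\p_t^ja(t)\|_{L^\infty}\le BR^jj!^s$ for all $j$ and $t$. Then, for $v\in H^{-1}(\R;L^2(\M))$ and almost every $x$,
\[
\|\mathsf m(av)(\cdot,x)\|_{L^2(\R)}\le CB\,\|\mathsf mv(\cdot,x)\|_{L^2(\R)},\qquad\|\mathsf m^{-1}a(\cdot,x)\|_{L^2(\R)}\le CB,
\]
where $C$ depends only on $s$, $s_1$, $R$ and $J$.
\end{lemma}

\begin{proof}
Integrating by parts $j$ times and optimizing in $j$, we see that the Fourier transform of $a$ in time satisfies $\|\hat a(\xi)\|_{L^\infty}\le CBe^{-c|\xi|^{1/s}}$. Since $s<s_1$, this gives the second bound. For the first one, subadditivity of $|\xi|^{1/s_1}$ gives
\[
e^{-|\xi|^{1/s_1}}|\widehat{av}(\xi,x)|\le CB\int e^{|\xi-\xi'|^{1/s_1}-c|\xi-\xi'|^{1/s}}\,e^{-|\xi'|^{1/s_1}}|\hat v(\xi',x)|\,d\xi',
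\]
and we conclude by Young's inequality.
\end{proof}

\small
\begin{thebibliography}{LMNN20}

\bibitem[Ale12]{Ale12} G.~Alessandrini. Strong unique continuation for general elliptic equations in 2D. \emph{J. Math. Anal. Appl.} 386, 2012.

\bibitem[AE08]{AE08} G.~Alessandrini and L.~Escauriaza. Null-controllability of one-dimensional parabolic equations. \emph{ESAIM Control Optim. Calc. Var.} 14, 2008.

\bibitem[AIM09]{AIM09} K.~Astala, T.~Iwaniec and G.~Martin. \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}. Princeton University Press, 2009.

\bibitem[BD08]{BD08} C.~Batty and T.~Duyckaerts. Non-uniform stability for bounded semi-groups on Banach spaces. \emph{J. Evol. Equ.} 8, 2008.

\bibitem[Ber53]{Ber53} L.~Bers. \emph{Theory of pseudo-analytic functions}. New York University, 1953.

\bibitem[BN55]{BN55} L.~Bers and L.~Nirenberg. On a representation theorem for linear elliptic systems with discontinuous coefficients and its applications. In \emph{Convegno Internazionale sulle Equazioni Lineari alle Derivate Parziali (Trieste, 1954)}. Cremonese, 1955.

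\bibitem[BM23]{BM23} N.~Burq and I.~Moyano. Propagation of smallness and control for heat equations. \emph{J. Eur. Math. Soc.} 25, 2023.

\bibitem[Car39]{Car39} T.~Carleman. Sur un probl\`eme d'unicit\'e pour les syst\`emes d'\'equations aux d\'eriv\'ees partielles \`a deux variables ind\'ependantes. \emph{Ark. Mat. Astr. Fys.} 26B, 1939.

\bibitem[Che55]{Che55} S.-S. Chern. An elementary proof of the existence of isothermal parameters on a surface. \emph{Proc. Amer. Math. Soc.} 6, 1955.

\bibitem[DOP02]{DOP02} A.~Doubova, A.~Osses and J.-P. Puel. Exact controllability to trajectories for semilinear heat equations with discontinuous diffusion coefficients. \emph{ESAIM Control Optim. Calc. Var.} 8, 2002.

\bibitem[FLL24]{FLL24} S.~Filippas, C.~Laurent and M.~L\'eautaud. Unique continuation for Schr\"odinger operators with partially Gevrey coefficients. arXiv:2401.14820, 2024.

\bibitem[Fil01]{Fil01} N.~Filonov. Second-order elliptic equation of divergence form having a compactly supported solution. \emph{J. Math. Sci.} 106, 2001.

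\bibitem[FI96]{FI96} A.~Fursikov and O.~Imanuvilov. \emph{Controllability of evolution equations}. Seoul National University, 1996.

\bibitem[GT01]{GT01} D.~Gilbarg and N.~Trudinger. \emph{Elliptic partial differential equations of second order}. Springer, 2001.

\bibitem[H\"or97]{Hor97} L.~H\"ormander. On the uniqueness of the Cauchy problem under partial analyticity assumptions. In \emph{Geometrical optics and related topics}. Birkh\"auser, 1997.

\bibitem[Jez25]{Jez25} C.~Jeznach. Preprint on unique continuation for elliptic equations with non-Lipschitz coefficients. arXiv, 2025.

\bibitem[KSW15]{KSW15} C.~Kenig, L.~Silvestre and J.-N. Wang. On Landis' conjecture in the plane. \emph{Comm. Partial Differential Equations} 40, 2015.

\bibitem[KT01]{KT01} H.~Koch and D.~Tataru. Carleman estimates and unique continuation for second-order elliptic equations with nonsmooth coefficients. \emph{Comm. Pure Appl. Math.} 54, 2001.

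\bibitem[Leb96]{Leb96} G.~Lebeau. \'Equation des ondes amorties. In \emph{Algebraic and geometric methods in mathematical physics}. Kluwer, 1996.

\bibitem[LR95]{LR95} G.~Lebeau and L.~Robbiano. Contr\^ole exact de l'\'equation de la chaleur. \emph{Comm. Partial Differential Equations} 20, 1995.

\bibitem[LRR11]{LRR11} J.~Le Rousseau and L.~Robbiano. Local and global Carleman estimates for parabolic operators with coefficients with jumps at interfaces. \emph{Invent. Math.} 183, 2011.

\bibitem[LMNN20]{LMNN} A.~Logunov, E.~Malinnikova, N.~Nadirashvili and F.~Nazarov. The Landis conjecture on exponential decay. arXiv:2007.07034, 2020.

\bibitem[Lun85]{Lun85} M.~Lundin. The extremal PSH for the complement of convex, symmetric subsets of $\R^N$. \emph{Michigan Math. J.} 32, 1985.

\bibitem[Mes92]{Mes92} V.~Z. Meshkov. On the possible rate of decay at infinity of solutions of second order partial differential equations. \emph{Math. USSR Sb.} 72, 1992.

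\bibitem[Mil74]{Mil74} K.~Miller. Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients. \emph{Arch. Rational Mech. Anal.} 54, 1974.

\bibitem[Mil10]{Mil10} L.~Miller. A direct Lebeau--Robbiano strategy for the observability of heat-like semigroups. \emph{Discrete Contin. Dyn. Syst. Ser. B} 14, 2010.

\bibitem[Pli63]{Pli63} A.~Pli\'s. On non-uniqueness in Cauchy problem for an elliptic second order differential equation. \emph{Bull. Acad. Polon. Sci.} 11, 1963.

\bibitem[Pom92]{Pom92} Ch.~Pommerenke. \emph{Boundary behaviour of conformal maps}. Springer, 1992.

\bibitem[Rob91]{Rob91} L.~Robbiano. Th\'eor\`eme d'unicit\'e adapt\'e au contr\^ole des solutions des probl\`emes hyperboliques. \emph{Comm. Partial Differential Equations} 16, 1991.

\bibitem[RZ98]{RZ98} L.~Robbiano and C.~Zuily. Uniqueness in the Cauchy problem for operators with partially holomorphic coefficients. \emph{Invent. Math.} 131, 1998.

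\bibitem[Sik04]{Sik04} A.~Sikora. Riesz transform, Gaussian bounds and the method of wave equation. \emph{Math. Z.} 247, 2004.

\bibitem[Tat95]{Tat95} D.~Tataru. Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem. \emph{Comm. Partial Differential Equations} 20, 1995.

\bibitem[Tat99]{Tat99} D.~Tataru. Unique continuation for operators with partially analytic coefficients. \emph{J. Math. Pures Appl.} 78, 1999.

\bibitem[Vek62]{Vek62} I.~N. Vekua. \emph{Generalized analytic functions}. Pergamon Press, 1962.

\bibitem[Wol92]{Wol92} T.~Wolff. A property of measures in $\R^N$ and an application to unique continuation. \emph{Geom. Funct. Anal.} 2, 1992.

\bibitem[Zua07]{Zua07} E.~Zuazua. Controllability and observability of partial differential equations: some results and open problems. In \emph{Handbook of differential equations: evolutionary equations, Vol.~III}. Elsevier, 2007.

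\end{thebibliography}

\end{document}
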